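# Three-dimensional lattice-based Latin hypercube designs with Zaremba index of order $n/\log n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The accuracy of a lattice-based Latin hypercube design in numerical integration is governed by its Zaremba index. In three dimensions, averaging over generators gives $n$-point designs with index of order $n/(\log n)^2$, while the conjectured order is $n/\log n$. We prove that the conjectured order is attained for at least $N^{1-\varepsilon}$ sample sizes in every interval $[N,(1+\varepsilon)N]$ with $N$ large. The same designs have wrap-around discrepancy $O\{n^{-1}(\log n)^{3/2}\}$ and separation distance arbitrarily close to the best possible. The main tool is a new correlation inequality for the action of $SL_3(\mathbb Z)$ on $\mathbb Z^3$.

## 1 Introduction

Large computer experiments need designs that fill the input space and integrate smooth outputs accurately. Good lattice point sets (Korobov, 1959) are natural candidates, since one integer vector specifies the whole design. He, Gong and Li (2025) searched numerically over these lattice-based Latin hypercube designs (LLHDs) and observed that the optimized ones do well under several criteria at once. This raises the question of how much can be gained by optimizing the generator.

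The classical measure of quality is the Zaremba index $\rho$. Averaging over generators gives $d$-dimensional lattice point sets with $\rho\gg n/(\log n)^{d-1}$ (Bakhvalov, 1959; Hlawka, 1962; Niederreiter, 1992, Chapter 5). For prime $n$ a typical generator already has this order. A conjecture usually attributed to Zaremba says that the best generators gain a whole logarithm, so that $\rho\gg n/(\log n)^{d-2}$. See Niederreiter (1978) for the history.

For $d=2$ the Fibonacci lattices attain the conjectured order. Bourgain and Kontorovich (2014) obtained it for almost all $n$. Following Moshchevitin, Murphy and Shkredov (2022), the preprints of Shkredov (2026) and Zhang (2026) announce it for all $n$. For $d\ge3$ we know of no published sequence of lattices that attains it. Bykovskii (2012) improved the classical discrepancy bound, but not the bound on $\rho$. The closest results concern real vectors, where no periodicity is required, and they lose a factor $\log\log$ (Badziahin and Velani, 2011; Badziahin, 2013).

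In this paper we prove the conjectured order for $d=3$, with no loss, for many $n$ in every interval $[N,(1+\varepsilon)N]$. The conditions on the lattice split into three groups, one for each coordinate. We satisfy one group by a Cantor-type construction. We then show that its solutions form a sparse pseudorandom graph on $\mathbb Z^3$. A triangle in this graph satisfies all three groups.

Section 2 reviews the criteria. Section 3 gives the construction and states the theorems. Section 4 compares the bounds with earlier ones, and Section 5 contains final remarks. All proofs are in the supplementary material.

## 2 Review of criteria for LLHDs

Let the entries of $v\in\mathbb Z^3$ be coprime to $n$, and put $\Lambda=\mathbb Z^3+\mathbb Zv/n$. After a shift by $1/(2n)$ in each coordinate, the $n$ points of $\Lambda\cap[0,1)^3$ form an LLHD. The dual lattice is $\Lambda^*=\{h\in\mathbb Z^3:h\cdot v\equiv0 \bmod n\}$. With $r(h)=\prod_i\max(1,|h_i|)$, define
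$$\rho=\min_{h\in\Lambda^*\setminus0}r(h),\qquad R_\theta=\sum_{h\in\Lambda^*\setminus0}r(h)^{-\theta}\quad(\theta>1).$$
Thus $R_\theta$ is the worst integration error over periodic functions whose Fourier coefficients are bounded by $r(h)^{-\theta}$.

The wrap-around discrepancy has the product kernel with factors $3/2-t+t^2$. Their Fourier coefficients are $4/3$ and $1/(2\pi^2h^2)$, so $c_{\rm WD}^2\asymp R_2$. The wrap-around projection criterion is given by
$$c_{\rm WP}^3=\frac1{n-1}\sum_{i=1}^{n-1}\prod_{j=1}^3w(iv_j/n)^{-2},$$
where $w$ is the distance to the nearest integer (He, Gong and Li, 2025).

We write $e(t)=e^{2\pi it}$. The notation $a\ll b$ means $|a|\le Cb$, and the constant $C$ may change from line to line. Matrix norms are operator norms.

## 3 Design construction methodology

### 3.1 The main result

**Theorem 1.** *Let $\theta>1$, let $\varepsilon>0$, and let $x_*\subset\mathbb R^3$ be a lattice of determinant one. There is a $C$ such that, for all large $N$, at least $N^{1-\varepsilon}$ integers $n\in[N,(1+\varepsilon)N]$ admit a three-dimensional $n$-point LLHD with*
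$$\rho\ge\frac{n}{C\log n},\qquad R_\theta\le C\frac{(\log n)^{\theta+1}}{n^\theta},\qquad c_{\rm WD}\le C\frac{(\log n)^{3/2}}n,\qquad c_{\rm WP}\le Cn^{1/3}\log n .$$
*Moreover, $n^{1/3}\Lambda=gx_*$ for a matrix $g$ with $\|g-I\|\le\varepsilon$.*

Put $G=SL_3(\mathbb R)$ and $\Gamma=SL_3(\mathbb Z)$, and let $X=G/\Gamma$ be the space of lattices of determinant one. For $x\in X$, let $\Delta(x)$ be the maximum of $|z|_\infty^{-3}$ over the nonzero vectors $z$ of $x$ and of its dual. Theorem 1 follows from bounds on
$$\Delta_H=\Delta\{\operatorname{diag}(H)\Lambda\},\qquad H_1,H_2,H_3\ge1,\quad H_1H_2H_3=n. \tag{1}$$
There are about $(\log n)^2$ essentially different $H$, and we need $\Delta_H\ll\log n$ for all of them.

For $\alpha\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$, put
$$u(\alpha)=\begin{pmatrix}1&0&\alpha_1\\0&1&\alpha_2\\0&0&1\end{pmatrix},\qquad a_Q=\operatorname{diag}(Q,Q,Q^{-2}),\qquad x_l(\alpha)=a_{2^l}u(\alpha)\mathbb Z^3 .$$
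Let $d_1=\operatorname{diag}(\frac14,2,2)$ and $d_2=\operatorname{diag}(2,\frac14,2)$. If $v_3=1$ and $\alpha=(v_1,v_2)/n$, then
$$\operatorname{diag}(H)\Lambda=\operatorname{diag}\{H_1,H_2,(H_1H_2)^{-1}\}\,u(\alpha)\mathbb Z^3. \tag{2}$$
When $H_3$ is the largest entry of $H$, this lattice is, up to a bounded diagonal matrix, one of the $d_j^{\,p}x_l(\alpha)$ with $8^l\ll n$ and $0\le p\le l/2$.

### 3.2 A correlation inequality and its consequence

Let $\Gamma_A=\{\gamma\in\Gamma:\|\gamma\|,\|\gamma^{-1}\|\le A\}$. For a rational vector $\xi$, let $\operatorname{den}\xi$ be its least common denominator. For a function $f$ on $\mathbb Z^3$, write $f_\eta(z)=f(z)e(\eta\cdot z/Q)$.

**Theorem 2.** *There are absolute constants $\kappa_1,C>0$ with the following property. Let $2\le B\le Q^{1/C}$, and let $\varphi:\mathbb Z^3\to[-1,1]$ be supported in $|z|\le Q$. Then $\varphi=\varphi^\flat+\varphi^\sharp$, where*

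*(i) $\varphi^\flat$ is a sum of at most $B^C$ terms $U(z/Q)e(\xi\cdot z)$ in which $\operatorname{den}\xi$, $\sup|U|$ and the Lipschitz constant of $U$ are at most $B^C$;*

*(ii) $\|\varphi^\sharp\|_2\ll Q^{3/2}$, and for $1\le A\le B$ and $|\eta|,|\eta'|\le B$,*
$$\sum_{\gamma\in\Gamma_A}\big|\langle\varphi^\sharp_\eta,\varphi^\sharp_{\eta'}\circ\gamma\rangle\big|\ll A^{3-\kappa_1}Q^3 .$$

For the indicator of the ball, the sum has order $A^3Q^3$. The saving in (ii) holds however small $A$ is compared with $Q$.

For $j=1,2$, let $P_j\subset G$ be the stabilizer of the basis vector $e_j$. For a bounded real Borel function $W$ on $X$, let $\|W\|_{(j)}$ be $\sup|W|$ plus the least $C$ such that $|W(e^Yx)-W(x)|\le C\|Y\|$ for all $x$ and all $Y$ in the Lie algebra of $P_j$. No regularity is required in other directions.

A *test of level $k$* is a function on $\mathbb T^2$ of the form
$$T(\alpha)=\int W_1^t\{x_k(\alpha)\}\,W_2^t\{x_k(\alpha)\}\,dt,$$
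where $t$ runs over a measure space. Its norm $\|T\|_{[k]}$ is the infimum of $\int\|W_1^t\|_{(1)}\|W_2^t\|_{(2)}\,dt$ over such representations. This norm is submultiplicative and dominates $\sup|T|$. Let $A_lT(\alpha)$ be the mean of $T$ over $\alpha+[-8^{-l},8^{-l}]^2$.

**Theorem 3.** *There is an absolute $\kappa>0$ such that, for $0\le m\le k$,*
$$\Big\|A_{k-m}T-\int T\Big\|_{L^2(\mathbb T^2)}\ll2^{-\kappa m}\|T\|_{[k]} .$$

### 3.3 Pruning the generators

Fix $\theta\in(1,2]$ and $L\ge1$. Put
$$D_{l,j}(x)=\sum_{0\le p\le l/2}\{\Delta(d_j^{\,p}x)/L\}^\theta .$$
Let $S_0=\mathbb T^2$. To obtain $S_l$, divide $S_{l-1}$ into grid squares of side $8^{-l}$ and delete each square on which $(D_{l,1}+D_{l,2})\{x_l(\alpha)\}\ge1$ throughout. Let $\mu_l$ be the uniform probability measure on $S_l$.

**Theorem 4.** *There are absolute constants $\eta_0\in(0,1/100]$ and $C_1$ with the following property. For each $\varepsilon_1>0$ there is a $C_*$ such that, if $k$ is large and $L=C_*k$, then $|S_k|\ge2^{-\varepsilon_1k}$ and*
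$$\mu_k(T)\le C_1\Big(\int T\Big)^{1-\eta_0}\|T\|_{[k]}^{\eta_0}\quad\text{for all tests }T\ge0, \tag{3}$$
$$\Big|\mu_k(T)-\int T\Big|\le\varepsilon_1\|T\|_{[k]}\quad\text{for all tests }T. \tag{4}$$

A pair $(z_1,z_2)$ in a lattice $x$ is *primitive* if it extends to a basis $(z_1,z_2,y)$, which we take to be positively oriented. Write the orthogonal projection of $y$ onto the plane of the pair as $\alpha_1z_1+\alpha_2z_2$. This defines $\alpha(x;z_1,z_2)\in\mathbb T^2$.

The designs of Theorem 1 are $\Lambda=Z^{-1}\mathbb Z^3$, where $Z=(z_1,z_2,z_3)$ is an integer matrix. Each of the pairs $(z_1,z_2)$, $(z_2,z_3)$, $(z_3,z_1)$ is primitive and has its $\alpha$ within $O(8^{-k})$ of $S_k$. Inequalities (3) and (4) will show that such matrices exist.

Several devices in the proofs have precedents. The split by coordinates extends the two-sided argument of Moshchevitin, Murphy and Shkredov (2022). Bounding an operator through a high power, as we do for Theorem 2, is familiar from Bourgain and Gamburd (2008). The proof of Theorem 4 combines a local-lemma induction, as in Peres and Schlag (2010), with a squaring step related to the densification of Conlon, Fox and Zhao (2015).

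## 4 Comparison of bounds

The table gives orders of magnitude for three-dimensional lattice designs.

| Criterion | Averaging over generators | Theorem 1 |
|---|---|---|
| $\rho$, at least | $n/(\log n)^2$ | $n/\log n$ |
| $R_\theta$, at most | $n^{-\theta}(\log n)^{2\theta}$ | $n^{-\theta}(\log n)^{\theta+1}$ |
| $c_{\rm WD}$, at most | $n^{-1}(\log n)^2$ | $n^{-1}(\log n)^{3/2}$ |

These gains are compatible with nearly optimal separation. If $x_*$ is the face-centered cubic lattice, the wrap-around separation distance is at least $(1-\varepsilon)2^{1/6}n^{-1/3}$. By Hales (2005), the constant $2^{1/6}$ is asymptotically the best possible among all designs.

## 5 Final remarks

Theorem 1 gives Zaremba's order in dimension three, but not for every $n$. We do not prove a matching upper bound for $\rho$, and the constants are too large for practical use. For $d\ge4$ the triangle becomes a simplex in a hypergraph. Our method would then need a version of Theorem 2 for functions of several vectors, which we have not proved.

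## SUPPLEMENTARY MATERIAL

### Known results used

Normalize Haar measure so that $X$ has mass one. For an independent pair $\omega=(\omega_1,\omega_2)\in\mathbb R^6$, let $g_\omega\in G$ have columns $\omega_1$, $\omega_2$ and $\omega_1\times\omega_2/|\omega_1\times\omega_2|^2$. In the coordinates $g_\omega u(y)$, Haar measure is a constant multiple of $d\omega\,dy$. The *index* of an independent pair in a lattice is the index of its integer span in the set of lattice points of its plane.

**(F1) Mean values** (Siegel, 1945; Rogers, 1955). The mean number of primitive vectors of $x\in X$ in a set is its volume divided by $\zeta(3)$. Let $\mathcal Y$ be the set of lattices containing $Qe_1$ and $Qe_2$. Unfolding gives a measure $\nu$ on $\mathcal Y$, invariant under every $u(y)$, such that
$$\int_X\sum_{z=(z_1,z_2)\text{ independent in }x}F(x,z)\,dx=Q^6\int_{\mathbb R^6}\int_{\mathcal Y}F(g_\omega x,Q\omega)\,d\nu(x)\,d\omega .$$
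The part of $\mathcal Y$ of index one is $\{a_Qu(\alpha)\mathbb Z^3\}$, and there $d\nu=c_0\,d\alpha$ with $c_0=1/\{\zeta(2)\zeta(3)\}$. The part of index $m$ has mass $c_0\sigma(m)m^{-3}$, where $\sigma$ is the sum of divisors. Restricting $x$ to a neighborhood of $\mathbb Z^3$ shows that $\mathbb Z^3$ has $O\{\sigma(m)m^{-3}Q^6\}$ pairs of index $m$ and length $O(Q)$.

**(F2) Convolution norms** (Knapp, 1986, Chapters V and VII). The set of $s\in G$ with $\|s\|\asymp A_1$ and $\|s^{-1}\|\asymp A_2$ has measure $O(A_1^2A_2^2)$. On it the Harish-Chandra function $\Xi$ is $(A_1A_2)^{-1+o(1)}$. Convolution by a nonnegative bi-$SO(3)$-invariant $f$ has norm $\int f\,\Xi$ on $L^2(G)$. Thickening the points of $\Gamma$ therefore gives $|\Gamma_A|\ll A^4$, and shows that convolution by $1_{\Gamma_A}$ has norm $O_\epsilon(A^{2+\epsilon})$ on $\ell^2(\Gamma)$.

**(F3) Equidistribution.** Let $\Gamma(q)$ be the principal congruence subgroup. Let $\Psi$ on $G/\Gamma(q)$ be bounded by one and $1$-Lipschitz under left translation, with mean $\overline\Psi$. Then, with absolute $c,C>0$, for every $g\in G$,
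$$\frac14\int_{[-1,1]^2}\Psi\{a_{2^m}u(y)g\}\,dy=\overline\Psi+O\big[\{q\Delta(g\mathbb Z^3)\}^C2^{-cm}\big].$$
This is the thickening argument of Kleinbock and Margulis (1996). Thickening by $r$ in the non-expanding directions costs $O(r)$ and produces a density of Lipschitz norm $O\{(q\Delta/r)^C\}$. The decay of matrix coefficients is uniform in $q$ (Oh, 2002).

**(F4) Multipliers** (the Ionescu–Wainger theorem for canonical fractions; Kosz et al., 2024). Fix a smooth $\Theta:\mathbb R\to[0,1]$, equal to one on $[-1,1]$ and supported in $[-2,2]$. For every even $p$ there is a $D$ such that, when $M^D\le Q$, the Fourier multiplier
$$t\mapsto\sum_{\xi\in\mathbb Q,\ \operatorname{den}\xi\le M}\Theta\{Q(t-\xi)/M\}$$
has norm $O_{p,\epsilon}(M^\epsilon)$ on $\ell^p(\mathbb Z)$.

**(F5) Weil's bound** (Weil, 1948). Let $f$ be a linear polynomial over $\mathbb F_p$ plus between one and four simple fractions, with distinct poles and nonzero residues. Then $\sum_se\{f(s)/p\}\ll\sqrt p$, where the sum omits the poles.

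### Two lemmas

**Lemma A.** *Let $b,c$ be integers with $0\le b<c\le P$, and let $0\ne\ell\in\mathbb Z^2$ with $|\ell|\le P$. Let $F_1,F_2$ be bounded by one and supported in the ball of radius $Q$. Then*
$$\sum_{(y_1,y_2)\text{ primitive}}e\{\ell\cdot\alpha(\mathbb Z^3;y_1,y_2)\}F_1(y_1)F_2(by_1+cy_2)\ll P^CQ^{6-1/400}.$$

*Proof.* We may assume that $Q$ is large and $P\le Q^{1/4}$. Let $t\in\mathbb Z^2$ be the first row of the $3\times2$ matrix $(y_1,y_2)$, let $V$ be the remaining block, and put $q=|\det V|$. All entries are at most $2Q$ in size. Put $R=Q^{1/100}$, $\lambda_0=\ell$, $\lambda_1=(0,1)$ and $\lambda_2=(c,-b)$.

Discard $V$ if one of the following holds:

- $q<Q^2/R$;
- the powerful part of $q$ exceeds $R$;
- for some $i$, the entries of $V\lambda_i^\perp$ have a common divisor exceeding $R$.

Each value of $q$ arises from $O(Q^{2+\epsilon})$ matrices. In the second case $q$ has a square divisor exceeding $R^{2/3}$. A given $m$ divides both entries of $V\lambda_i^\perp$ for a proportion $O\{(P/m+1/Q)^2\}$ of the matrices. Hence the discarded proportion is $O(P^CQ^\epsilon R^{-1/3})$.

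Fix a remaining $V$. Its entries may be assumed coprime, as otherwise no pair is primitive. Then the kernel of $V$ modulo $q$ is cyclic of order $q$, with a generator $k$. The pair is primitive exactly when $s=t\cdot k$ is a unit modulo $q$.

In that case write a third basis vector as $\alpha_1'y_1+\alpha_2'y_2+e_1/\det V$. Its integrality gives $\alpha'\equiv\pm\bar sk/q \pmod 1$, where $\bar s$ is the inverse of $s$ and the sign depends only on $V$. Also $\alpha-\alpha'\ll Q/q^2$. We may therefore replace the exponential by
$$E(s)=e(\pm k_0\bar s/q),\qquad k_i=\lambda_i\cdot k,$$
with $E=0$ at nonunits. Each $\gcd(k_i,q)$ divides $V\lambda_i^\perp$, so it is at most $R$.

Replace $t$ by $t+h_1\lambda_1+h_2\lambda_2$ and average over $1\le h_1,h_2\le Q^{1/2}$. The factor $F_1$ does not depend on $h_1$, and $F_2$ does not depend on $h_2$. Apply Cauchy–Schwarz twice. The fourth power of the modulus of the mean over $|t|_\infty\le3Q$ is then at most the mean, over $t,h_1,h_1',h_2,h_2'$, of $E_4(t\cdot k)$, where
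$$E_4(s)=E(s+h_1k_1+h_2k_2)\,\overline{E(s+h_1'k_1+h_2k_2)}\,\overline{E(s+h_1k_1+h_2'k_2)}\,E(s+h_1'k_1+h_2'k_2).$$
The terms with $h_1=h_1'$ or $h_2=h_2'$ contribute $O(Q^{-1/2})$.

For the other terms, factor each Fourier coefficient of $E_4$ modulo $q$ by the Chinese remainder theorem. Fact (F5) applies at each prime that divides $q$ exactly once and does not divide $2k_0k_1k_2(h_1-h_1')(h_2-h_2')$. The rest of $q$ is $O(R^4Q)$. So the normalized Fourier coefficients are $O(R^3Q^{-1/2+\epsilon})$.

The points $jk/q$ lie in $V^{-1}\mathbb Z^2$, so they are $\gg1/Q$ apart. Hence the means over $t$ of $e(jt\cdot k/q)$, for $j$ modulo $q$, have absolute values summing to $O(\log^2Q)$. The mean of $E_4$ is therefore $O(Q^{-1/4})$, which suffices. ∎

Define the *level* of $t\in\mathbb T^3$ at scale $Q$ as $\min_\xi\max(\operatorname{den}\xi,\,Q|t-\xi|_\infty)$, where $\xi$ runs over rational points.

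**Lemma B.** *There are absolute constants $C_0\ge1$ and $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, $P=Q^\delta$ and $A=Q^3/P$. Let $|f|\le1$ be supported in $|z|\le Q$, and suppose that $|\hat f|\le Q^3P^{-C_0}$ at all points of level at most $P^{C_0}$. Then*
$$\sum_{\gamma\in\Gamma_A}|\langle f,f\circ\gamma\rangle|^2\ll_\delta A^2Q^6P^{-1/2}.$$

*Proof.* Majorize $1_{\Gamma_A}$ by $\Theta_A(\gamma)=\Theta(\|\gamma\|/A)\Theta(\|\gamma^{-1}\|/A)$ and expand the square. We obtain
$$\sum_{\gamma,z_1,z_2}\Theta_A(\gamma)f(z_1)\overline{f(z_2)}\,\overline{f(\gamma z_1)}f(\gamma z_2).$$
Call a term exceptional if $(z_1,z_2)$ is dependent, or has index above $P$, or if $|z_1\times z_2|$ or $|\gamma z_1\times\gamma z_2|$ is at most $2Q^2/P^2$.

*Exceptional terms.* For $g,g'$ near the identity, put $x=g\mathbb Z^3$ and $s=g'\gamma g^{-1}$. Up to a constant, the number of exceptional terms is then at most the integral, over $x\in X$ and $\|s^{\pm1}\|\ll A$, of the number of similarly exceptional pairs of $x$ in
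$$E_s=\{z:|z|,|sz|\le2Q\}.$$
Split dyadically according to $\|s\|\asymp A_1$ and $\|s^{-1}\|\asymp A_2$. If $s_i$ are the singular values of $s$, then $E_s$ is comparable to a box with sides $Q\min(1,1/s_i)$. Its volume has order $Q^3/\max(A_1,A_2)$. We apply (F1) and (F2).

Dependent pairs have the form $(az,bz)$ with $z$ primitive, and their mean number is $O(1+|E_s|)$. They contribute $O(A^4+A^3Q^3)$.

All independent pairs in one dyadic class contribute $O\{Q^6\min(A_1,A_2)^2\}$, and these bounds sum to $O(A^2Q^6)$. The pairs of index above $P$ form a proportion $O(1/P)$. The classes with $\min(A_1,A_2)\le A/P$ contribute $O(A^2Q^6/P)$.

In each other class the middle singular value lies between $1/(CP)$ and $CP$. So both $E_s$ and $sE_s$ have one side $\gg Q$ and another side $\gg Q/P$. The pairs with a small cross product then form a proportion $O(P^{-1}\log P)$. Altogether there are $O(A^2Q^6P^{-1/2})$ exceptional terms.

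*The other terms.* Fix an independent pair $(z_1,z_2)$ of index at most $P$ with $|z_1\times z_2|\ge Q^2/P^2$. Insert the factor $1-\Theta(P^2|\gamma z_1\times\gamma z_2|/Q^2)$, which changes only exceptional terms. It suffices to show that the sum over $\gamma$ is $O(Q^6P^{-3})$.

Choose $\gamma_0\in\Gamma$ with $z_1=\gamma_0(ae_1)$ and $z_2=\gamma_0(be_1+ce_2)$, where $a\ge1$, $0\le b<c$ and $ac\le P$. Let $y=(y_1,y_2)$ be the first two columns of $\gamma\gamma_0$. Then $\gamma z_1=ay_1$ and $\gamma z_2=by_1+cy_2$.

For a given primitive $y$, we have $\gamma\gamma_0=g_{y/Q}a_Qu(t)$, where $t$ runs over $\alpha(\mathbb Z^3;y)+\mathbb Z^2$. Writing $\gamma_0=g_0a_Qu(t_0)$ in the same way gives
$$\gamma=g_{y/Q}\,u\{Q^3(t-t_0)\}\,g_0^{-1}.$$
On the support of the sum, $g_{y/Q}^{\pm1}$ and $g_0^{\pm1}$ have norm $O(P^C)$. Since $Q^3/A=P$, summing the weights over $t$ gives $\Phi\{y/Q,\alpha(\mathbb Z^3;y)\}$ for a function $\Phi$ with supremum and Lipschitz constant $O(P^C)$.

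Approximate $\Phi$ on the relevant bounded set, within $P^{-3}$, by a trigonometric polynomial of degree $O(P^C)$. The phases in $y/Q$ can be absorbed into the two factors $f$. We are left with sums of the form in Lemma A, with total coefficient mass $O(P^C)$. In them $|\ell|\ll P^C$, and $F_2=f_\eta$ with $|\eta|\ll P^C$. When $\ell\ne0$, Lemma A suffices if $\delta_0$ is small.

When $\ell=0$, replace the indicator of primitivity by $\sum_{m\le M,\ m\mid y_1\times y_2}\mu(m)$, where $\mu$ is the Möbius function. By (F1) the error is $O(Q^6M^{-1/2}+Q^3M)$. For fixed $y_1$ and $m$, the condition on $by_1+cy_2$ is periodic modulo $cm$. By the hypothesis on $\hat f$, the sum over this variable is $O\{(cm)^3Q^3P^{-C_0}\}$. Take $M$ to be a large power of $P$, then $C_0$ large, and finally $\delta_0$ small. ∎

### Proof of Theorem 2

Fix an even $p\ge40C_0+22$, and take $D\ge2p$ for which (F4) holds. Put $\delta=\min\{\delta_0,1/(4DC_0)\}$. Let $\Pi_M$ be the operator obtained by applying the multiplier of (F4) in each of the three coordinates.

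Put $M_0=B^{40/\delta}$ and $M_{j+1}=M_j^2$. Let $J$ be the last index with $M_J^D\le Q$, which exists if the constant $C$ in the theorem is large. Define $\varphi^\flat=\Pi_{M_0}\varphi$.

We have $\Pi_M\varphi(z)=\sum_\xi U_\xi(z/Q)e(\xi\cdot z)$, where each coordinate of $\xi$ has denominator at most $M$. Each $U_\xi$ has spectrum in $[-2M,2M]^3$, is $O(1)$, and is $O(M)$-Lipschitz. For $|t|\ge2$, $U_\xi(t)$ decays faster than any power of $M|t|$. This gives (i), and Plancherel's theorem gives $\|\varphi^\sharp\|_2\ll Q^{3/2}$.

For a function $c$ on $\Gamma$ write $\pi(c)f=\sum_\gamma c(\gamma)f\circ\gamma^{-1}$. For (ii) it suffices to prove
$$\|\pi(c)\varphi^\sharp_\eta\|_2\ll A^{3-\kappa_1}Q^{3/2}\qquad\text{whenever }|c|\le1_{\Gamma_A},\ 2\le A\le B. \tag{5}$$

*Splitting by level.* Write $\varphi^\sharp_\eta=\sum_{j\le J}f_j$, where $f_j=\{(\Pi_{M_{j+1}}-\Pi_{M_j})\varphi\}_\eta$ for $j<J$ and $f_J=(\varphi-\Pi_{M_J}\varphi)_\eta$. The spectrum of $f_j$ has levels above $M_j/2$, and for $j<J$ these levels are $O(M_{j+1}^3)$. An element of $\Gamma_A$ changes levels by a factor $O(A)$. So the spectra of the $f_j$ have bounded overlap, and so do those of the $\pi(c)f_j$. Thus
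$$\sum_j\|f_j\|_2^2\ll Q^3,\qquad\|\pi(c)\varphi^\sharp_\eta\|_2^2\ll\sum_j\|\pi(c)f_j\|_2^2. \tag{6}$$

*Changing the scale.* For $j<J$, write $f_j(z)=\sum_\xi U_\xi(z/Q)e(\xi\cdot z)$ with new functions $U_\xi$. Let $\tilde f_j$ be the same expression with $Q$ replaced by $Q_j=M_{j+1}^D$.

By Poisson summation, each of
$$Q^{-3}\|f_j\|_2^2,\qquad Q^{-3}\|f_j\|_p^p,\qquad Q^{-3}\|\pi(c)f_j\|_2^2$$
is unchanged when $(Q,f_j)$ is replaced by $(Q_j,\tilde f_j)$. Indeed, at both scales the rational frequencies that arise on expanding are separated by more than the widths of the spectra. Only the terms whose rational frequencies cancel survive, and each of these is an integral that does not involve the scale.

Put $Q_J=Q$ and $\tilde f_J=f_J$. For every $j$ we have $M_j\ge Q_j^{2C_0\delta}$ and $B^2\le Q_j^{\delta/20}$. By (F4), $\|\tilde f_j\|_p^p\ll Q_j^{3+\delta}$.

Let $f$ be $\tilde f_j$ restricted to the set where $|z|\le2Q_j$ and $|\tilde f_j|\le Q_j^{\delta/20}$. By the choice of $p$ and the decay of the $U_\xi$,
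$$\|\tilde f_j-f\|_1+\|\tilde f_j-f\|_2^2\ll Q_j^{3-2C_0\delta}. \tag{7}$$
The Fourier transform of $\tilde f_j$ vanishes at levels up to $M_j/2$ at scale $Q_j$. Hence Lemma B applies, at scale $2Q_j$, to a constant multiple of $Q_j^{-\delta/20}f$. With $A_*=(2Q_j)^{3-\delta}$ it gives
$$\sum_{\gamma\in\Gamma_{A_*}}|\langle f,f\circ\gamma\rangle|^2\ll A_*^2Q_j^{6-3\delta/10}. \tag{8}$$

*Taking a high power.* Let $m$ be the largest integer with $A^{2m}\le A_*$. Then $m\ge2^j$ and $A_*\le A^{2m}Q_j^{\delta/20}$.

We have $\{\pi(c)^*\pi(c)\}^m=\pi(c_m)$, where $c_m$ is supported in $\Gamma_{A_*}$. By (F2), $\|c_m\|_2\le(C_\epsilon A^{2+\epsilon})^{2m}$. Take $\epsilon=\kappa_1=\delta/60$. Cauchy–Schwarz, (8) and $Q_j\gg A^{2m/3}$ give
$$\langle\pi(c_m)f,f\rangle\ll(CA^{3+\epsilon})^{2m}Q_j^{3-\delta/10}\ll(CA^{3-\kappa_1})^{2m}Q_j^3 .$$
Put $b_j=Q^{-3}\|f_j\|_2^2$. Hölder's inequality for the spectral measure of $\pi(c)^*\pi(c)$ at $f$ now yields
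$$Q_j^{-3}\|\pi(c)f\|_2^2\ll A^{6-2\kappa_1}b_j^{1-1/m}\le A^{6-2\kappa_1}(2b_j+2^{1-m}).$$
By (7), restoring $\tilde f_j-f$ adds $O(A^8Q_j^{-2C_0\delta})=O(Q_j^{-\delta})$. Summing over $j$ and using (6) proves (5). ∎

### Proof of Theorem 3

We first record a tail bound. For $H_1,H_2,t\ge1$, the lattice on the right of (2) satisfies
$$|\{\alpha\in\mathbb T^2:\Delta>t\}|\ll t^{-1}+t^{-2/3}/\min(H_1,H_2). \tag{9}$$
Put $r=t^{-1/3}$. A dual vector shorter than $r$ needs $h\ne0$ with $|h_i|<rH_i$ and $w(h\cdot\alpha)<r/(H_1H_2)$. There are $O(r^2H_1H_2+r\max H_i)$ such $h$. A lattice vector shorter than $r$ needs $0<q<rH_1H_2$ with $w(q\alpha_i)<r/H_i$ for $i=1,2$. A union bound gives (9).

We may assume that $T=W_1(x_k)W_2(x_k)$ with $\|W_j\|_{(j)}\le1$, and that $m$ is large. Put $Q=2^k$, and now let
$$r=2^{-c_1m},\qquad B_1=2^{c_2m},\qquad B_2=2^{c_3m}.$$
Here $c_3$ is a small absolute constant, $c_2$ is small in terms of $c_3$, and $c_1$ is small in terms of $c_2$. It suffices to show that $A_{k-m}T$ is within $O(r)$ of some constant in $L^2$.

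*Step 1: passing to functions on $\mathbb Z^3$.* Let $\vartheta$ and $\chi$ be smooth probability densities at scale $r$, supported within $r$ of $I\in G$ and of $(e_1,e_2)\in\mathbb R^6$. For $g_0\in G$ and $x\in\mathcal Y$, define
$$\mathcal T[\varphi,\psi](x)=\int\chi(\omega)\sum_{g:\ g\mathbb Z^3=g_\omega x}\vartheta(gg_0^{-1})\varphi(z_1)\psi(z_2)\,d\omega,\qquad z_i=Qg^{-1}\omega_i\in\mathbb Z^3 .$$
We also regard this as a function of $\alpha$, through $x=x_k(\alpha)$.

Let $g_0$ run over a fundamental domain of reduced bases, so that $\|g_0\|\ll\Delta(g_0\mathbb Z^3)^{1/3}$. Then $\int\mathcal T[1,1]\,dg_0=1$. By (9), the range $\|g_0\|>1/r$ contributes $O(r)$ in $L^2$, and we omit it.

For $y$ near $e_1$, choose $p(y)\in G$ smoothly with $p(y)e_1=y$ and $p(e_1)=I$. Put
$$\varphi(z)=W_1\{p(g_0z/Q)^{-1}g_0\mathbb Z^3\}\quad\text{if }|g_0z/Q-e_1|\le Cr,$$
and $\varphi(z)=0$ otherwise. For each term of $\mathcal T$, the matrix $g_\omega^{-1}gg_0^{-1}p(g_0z_1/Q)$ fixes $e_1$ and is within $O(r)$ of $I$. Hence $W_1(x)=\varphi(z_1)+O(r)$. Define $\psi$ from $W_2$ in the same way.

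Then $T=\int\mathcal T[\varphi,\psi]\,dg_0+O(r)$ in $L^2$, so it suffices to treat each $g_0$ separately. Only vectors of length at most $Q'=CQr^{-2}$ occur in $\mathcal T$. Apply Theorem 2 at scale $Q'$, to $\varphi$ with $B_1$ and to $\psi$ with $B_2$. This gives
$$\mathcal T[\varphi,\psi]=\mathcal T[\varphi^\sharp,\psi]+\mathcal T[\varphi^\flat,\psi^\sharp]+\mathcal T[\varphi^\flat,\psi^\flat]. \tag{10}$$
Each term is bounded by $B_2^C$.

*Step 2: the first two terms.* Consider $\mathcal T=\mathcal T[\varphi^\sharp,\psi]$, and put $B=B_1$ and $B_0=r^{10}B$. Let $\varrho$ be a smooth even probability density on $\mathbb R^2$ at scale $B_0$, supported in $|y|\le B_0$. Put $\mathcal T'(x)=\int\varrho(y)\mathcal T\{u(y)x\}\,dy$.

Since $u(y)x_k(\alpha)=x_k(\alpha+8^{-k}y)$, we have
$$A_{k-m}\mathcal T=A_{k-m}\mathcal T'+O(8^{-m}B_2^C).$$
Enlarging the torus to all of $\mathcal Y$ gives
$$c_0\int|\mathcal T'|^2d\alpha\le\iint(\varrho*\varrho)(y)\,\mathcal T(x)\overline{\mathcal T\{u(y)x\}}\,d\nu(x)\,dy.$$

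Insert the definition of $\mathcal T$, with variables $\omega$ and $\omega'$. Apply (F1) to $(x,\omega)$. Change variables from $(\omega',y)$ to $s=g_{\omega'}u(y)g_\omega^{-1}\in G$, and write $s=g'\gamma g^{-1}$. The right side becomes a constant multiple of
$$Q^{-6}\iint\vartheta(gg_0^{-1})\vartheta(g'g_0^{-1})\sum_{\gamma\in\Gamma}\sum_{z_1,z_2\in\mathbb Z^3}J_s\Big(\frac{gz}Q,\frac{g'\gamma z}Q\Big)\varphi^\sharp(z_1)\overline{\varphi^\sharp(\gamma z_1)}\,\psi(z_2)\overline{\psi(\gamma z_2)}\,dg\,dg'.$$
Here $J_s(\omega,\omega')=\chi(\omega)\chi(\omega')(\varrho*\varrho)(y)$, where $y$ consists of the entries $(1,3)$ and $(2,3)$ of $g_{\omega'}^{-1}sg_\omega$.

Only terms with $\|s^{\pm1}\|\ll B_0$ occur, and for them $\gamma\in\Gamma_B$. Their Fourier transforms satisfy
$$\hat J_s(\eta)\ll r^{-C}B^{-2}(1+|\eta|)^{-100},\qquad\eta\in\mathbb R^{12}.$$
Fourier inversion separates the sums over $z_1$ and $z_2$. By Cauchy–Schwarz, the range $|\eta|>B^{1/2}$ contributes $O(r^{-C}B^{-1})$.

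In the remaining range, group the $\gamma$ dyadically according to $\max\|\gamma^{\pm1}\|\asymp A$. The sum over $z_2$ is $O(Q'^3/A)$, because $z_2$ or $\gamma z_2$ lies in a slab of width $O(Q'/A)$. By Theorem 2, the absolute values of the sums over $z_1$ add up to $O(A^{3-\kappa_1}Q'^3)$. Hence
$$\int|\mathcal T'|^2d\alpha\ll r^{-C}B_1^{-\kappa_1}.$$
With the two vectors exchanged, the same argument gives $r^{-C}B_1^CB_2^{-\kappa_1}$ for the second term of (10). Both bounds are $O(r^2)$.

*Step 3: the last term.* Fix $\omega$, and fix one term from each of $\varphi^\flat$ and $\psi^\flat$. Let $q\le B_2^C$ be a common denominator of their frequencies.

In the definition of $\mathcal T$ we have $g=g_\omega a_Qu(\alpha)\gamma$ and $z_i=\gamma^{-1}e_i$, with $\gamma\in\Gamma$. The rational phases depend only on $\gamma$ modulo $q$, and the other factors are Lipschitz functions of $g$. So the sum over $\gamma$ equals $\Psi\{a_Qu(\alpha)\}$ for a function $\Psi$ on $G/\Gamma(q)$ with supremum and Lipschitz constant at most $B_2^C$.

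Apply (F3) at the point $a_{2^{k-m}}u(\alpha)$, and use (9) for the $\alpha$ at which $\Delta\{x_{k-m}(\alpha)\}$ is large. After applying $A_{k-m}$, our function is within $O(B_2^C2^{-c'm})$ of a constant in $L^2$, for an absolute $c'>0$. Summing over the terms and integrating over $\omega$ gives $O(r)$. ∎

### Proof of Theorem 4

For $|y|_\infty\le1$, the matrix $a_{2^m}u(y)$ normalizes $P_1$ and $P_2$, and it expands their Lie algebras by $O(8^m)$. Hence there is an absolute $C_2$ such that
$$\|T\|_{[l-m]}\le C_2^m\|T\|_{[l]},\qquad\|A_{l-m}T\|_{[l-m]}\le C_2^m\|T\|_{[l]}\qquad(1\le m\le l). \tag{11}$$
Choose $\eta_0\le1/100$ so small that $(4^\kappa C_2^4)^{\eta_0}\le2^\kappa$. We may assume $\kappa\le1$. Let $0<\beta\le\kappa\eta_0/2$.

*Claim: if $|S_i|\ge2^{-\beta}|S_{i-1}|$ for $1\le i\le l$, then (3) holds at level $l$.*

We use induction on $l$. Let $T\ge0$, $\|T\|_{[l]}=1$ and $\tau=\int T>0$. Put $m=\lceil(2/\kappa)\log_2(2/\tau)\rceil$, so that $2^{\beta m}\le4\tau^{-\eta_0}$. If $m\ge l$, then $\mu_l(T)\le2^{\beta l}\tau\le4\tau^{1-\eta_0}$.

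Otherwise put $Y=A_{l-m}T-\tau$. The set $S_{l-m}$ is a union of grid squares of side $8^{m-l}$. The mean of $T$ on such a square is at most $4A_{l-m}T$ at each of its points. Therefore
$$\mu_l(T)\le2^{\beta m}\mu_{l-m}(T)\le4\cdot2^{\beta m}\{\tau+\mu_{l-m}(Y^2)^{1/2}\}.$$
Now $Y^2$ is a nonnegative test of level $l-m$. Its norm is at most $4C_2^{2m}$ by (11), and its mean is $O(4^{-\kappa m})$ by Theorem 3. The induction hypothesis gives
$$\mu_{l-m}(Y^2)\ll C_12^{-\kappa m}\le C_1\tau^2 .$$
Thus $\mu_l(T)\le16(1+C\sqrt{C_1})\tau^{1-\eta_0}$, with $C$ absolute. This proves the claim when $C_1$ is a large absolute constant.

*The size of $S_k$.* The function $W_j=\min(1,D_{l,j})$ has $\|W_j\|_{(j)}\ll1$. Indeed, $\log\Delta$ is Lipschitz under left translation, and conjugation by $d_j^{\,p}$ does not expand the Lie algebra of $P_j$.

The test $T_l=(W_1+W_2)(x_l)$ is at least one on the squares deleted at step $l$. Since $\theta>1$, (9) gives, for $l\le k$,
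$$\int T_l\ll_\theta\sum_{p\le l/2}\big(L^{-1}+L^{-2/3}2^{2p-l}\big)\ll k/L+L^{-2/3}.$$
Suppose that the hypothesis of the claim holds up to $l-1$. By the claim and (11),
$$1-|S_l|/|S_{l-1}|\le\mu_{l-1}(T_l)\ll_\theta(k/L+L^{-2/3})^{1-\eta_0}.$$
If $C_*$ is large in terms of $\beta$ and $\theta$, this is at most $1-2^{-\beta}$. By induction the hypothesis holds up to $k$. This proves (3) and $|S_k|\ge2^{-\beta k}$.

*Proof of (4).* Let $\|T\|_{[k]}=1$, fix $m\le k/2$, and put $Y=A_{k-m}T-\int T$. The measures $\mu_k$ and $\mu_{k-2m}$ differ by $O(\beta m)$ in total variation. Since $S_{k-2m}$ is a union of squares of side $8^{2m-k}$,
$$\mu_{k-2m}(T)=\mu_{k-2m}(A_{k-m}T)+O(8^{-m}).$$
The claim, (11) and Theorem 3 give $\mu_{k-2m}(Y^2)\ll2^{-\kappa m}$. Hence
$$\Big|\mu_k(T)-\int T\Big|\ll\beta m+2^{-\kappa m/2}.$$
Choose $m$ large and then $\beta\le\varepsilon_1$ small. ∎

### Proof of Theorem 1

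Since $R_{\theta'}\le\rho^{\theta-\theta'}R_\theta$ for $\theta'>\theta$, we may assume $\theta\le2$. Write $x_*=g_*^{-1}\mathbb Z^3$ with $g_*\in G$. Choose $Q=2^k$ and $\lambda\in[1,2)$ with $(\lambda Q)^3=(1+\varepsilon/2)N$.

Let $\Omega_i$ be the set of integer points in the cube with center $\lambda Qg_*e_i$ and side $\varepsilon'Q$. Fix $\varepsilon'$ so small that every $Z=(z_1,z_2,z_3)\in\prod_i\Omega_i$ satisfies
$$n=\det Z\in[N,(1+\varepsilon)N],\qquad\|n^{1/3}Z^{-1}g_*-I\|\le\varepsilon .$$
Give each $\Omega_i$ its uniform probability measure. In Steps 1 to 3 the implied constants do not depend on $\varepsilon_1$.

*Step 1: the graph.* Let $\vartheta\ge0$ be smooth with $\int\vartheta^2=1$, supported in a small neighborhood of $I$ that injects into $X$. On $\Omega_1\times\Omega_2$, let $K^0$ be the indicator of the primitive pairs, and put
$$K(z_1,z_2)=\frac{K^0(z_1,z_2)}{|S_k|}\int\vartheta(g)^2\,1_{S_k}\{\alpha(g\mathbb Z^3;gz_1,gz_2)\}\,dg .$$
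For a real function $F$ on $\Omega_1\times\Omega_2$, let $\|F\|_\otimes$ be the infimum of $\sum_i\|\varphi_i\|_\infty\|\psi_i\|_\infty$ over the representations $F=\sum_i\varphi_i\otimes\psi_i$. Extend all functions by zero, and define
$$T_F(\alpha)=\int\sum_{g:\ g\mathbb Z^3=g_\omega x_k(\alpha)}\vartheta(g)^2F(Qg^{-1}\omega_1,Qg^{-1}\omega_2)\,d\omega .$$
By (F1), $\langle K,F\rangle=c\,\mu_k(T_F)$ and $\langle K^0,F\rangle=c\int T_F$, with the same constant $c\asymp1$.

The sum over $g$ has at most one nonzero term, and $\omega$ stays in a compact set of independent pairs. The function
$$x\mapsto\sum_{g\mathbb Z^3=g_\omega x}\vartheta(g)\varphi(Qg^{-1}\omega_j)$$
has $\|\cdot\|_{(j)}\ll\|\varphi\|_\infty$, because moving $x$ by $P_j$ leaves $g^{-1}\omega_j$ unchanged. Hence $\|T_F\|_{[k]}\ll\|F\|_\otimes$. With $E=K-K^0$, Theorem 4 gives
$$\langle K,F\rangle\ll\|F\|_1^{1-\eta_0}\|F\|_\otimes^{\eta_0}\quad(F\ge0),\qquad|\langle E,F\rangle|\ll\varepsilon_1\|F\|_\otimes. \tag{12}$$

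*Step 2: the singular values of $E$.* Apply the first bound in (12) to indicators of rectangles and integrate over level sets. This gives
$$\langle|E|,|\varphi|\otimes|\psi|\rangle\ll\|\varphi\|_{3/2}\|\psi\|_{3/2}. \tag{13}$$
Apply the same bound to $F^2$ and use Cauchy–Schwarz. This gives, for signed $F$,
$$|\langle E,F\rangle|\ll\|F\|_2^{1-\eta_0}\|F\|_\otimes^{\eta_0}. \tag{14}$$
Truncating a unit vector of $L^2$ at height $M$ changes it by at most $M^{-1/3}$ in $L^{3/2}$. So (12) and (13) show that the operator norm of $E$ is $O(\varepsilon_1M^2+M^{-1/3})$, which is $O(\varepsilon_1^{1/7})$ for a suitable $M$.

Suppose that $E$ has $m$ singular values of size at least $t$. By (13), the corresponding unit singular vectors have $L^3$ norm $O(1/t)$. Truncate them at height $M=C'mt^{-3}$, which changes each by $O\{(C'm)^{-1/2}\}$ in $L^2$.

Let $F$ be the sum of the $m$ tensor products of truncated left and right singular vectors. For large $C'$,
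$$\langle E,F\rangle\ge mt/2,\qquad\|F\|_2\ll m^{1/2},\qquad\|F\|_\otimes\ll m^3t^{-6}.$$
By (14), $m^{1/2-3\eta_0}\ll t^{-1-6\eta_0}$, and so $m\ll t^{-5/2}$. The sum of the cubes of the singular values of $E$ is therefore $O(\varepsilon_1^{1/14})$.

*Step 3: counting triangles.* Define kernels in the same way on $\Omega_2\times\Omega_3$ and $\Omega_3\times\Omega_1$. Each $K^0$ has Schatten $3$-norm at most one. Hölder's inequality for traces gives
$$\mathbb E\,K(z_1,z_2)K(z_2,z_3)K(z_3,z_1)=\mathbb E\,K^0(z_1,z_2)K^0(z_2,z_3)K^0(z_3,z_1)+O(\varepsilon_1^{1/42}).$$
The main term is bounded below. Indeed, modulo a prime $p$ the three pairs are all independent with a probability that is positive and is $1-O(p^{-2})$. By (F1), the primes above $M$ exclude a proportion $O(1/M)$.

Fix $\varepsilon_1<\varepsilon$ so small that the left side is bounded below. Since $K\le Q^{\varepsilon_1}$, the product is positive for $\gg Q^{9-3\varepsilon_1}$ matrices $Z$. Given a primitive pair $(z_1,z_2)$ and the value of $\det Z$, the vector $z_3$ is determined modulo $\mathbb Zz_1+\mathbb Zz_2$. So each determinant occurs $O(Q^6)$ times, and these matrices give $\gg N^{1-\varepsilon_1}$ values of $n$.

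*Step 4: the design.* Take such a $Z$, and put $\Lambda=Z^{-1}\mathbb Z^3$. Since $(z_1,z_2)$ is primitive, $\Lambda$ has a basis $e_1$, $e_2$, $(\alpha_1,\alpha_2,1/n)$. So $\Lambda/\mathbb Z^3$ is cyclic of order $n$, and its third coordinate takes each value $i/n$ once. The other two pairs give the same conclusion for the other coordinates. Hence $\Lambda$ defines an LLHD, and the assertion about $x_*$ holds by the choice of $\varepsilon'$.

The vector $\alpha_1z_1+\alpha_2z_2+z_3/n$ completes $(z_1,z_2)$ to a basis of $\mathbb Z^3$. Thus $\alpha=\alpha(g\mathbb Z^3;gz_1,gz_2)+O(1/n)$ for $g$ near $I$. Since $K(z_1,z_2)>0$, the point $\alpha$ is within $O(8^{-k})$ of $S_k$.

For each $1\le l\le k$, it is therefore within $O(8^{-l})$ of a point $\alpha'$ with $(D_{l,1}+D_{l,2})\{x_l(\alpha')\}<1$. The lattices $x_l(\alpha)$ and $x_l(\alpha')$ differ by a bounded element of $P_1\cap P_2$. Consequently
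$$\sum_{j=1,2}\ \sum_{0\le p\le l/2}\Delta\{d_j^{\,p}x_l(\alpha)\}^\theta\ll L^\theta\qquad(0\le l\le k),$$
the case $l=0$ being trivial. By (2), this covers all $H$ whose largest entry is $H_3$. The other two pairs cover the remaining $H$.

Let $\mathcal H$ be a maximal subset of the $H$ in (1) whose logarithms are $1$-separated. We have proved
$$\max_H\Delta_H\ll\log n,\qquad\sum_{H\in\mathcal H}\Delta_H^\theta\ll(\log n)^{\theta+1}. \tag{15}$$
It follows that the second bound also holds with $2$ in place of $\theta$.

*Step 5: the criteria.* By a packing argument, a cube of side $O(r)$ about the origin contains $O(r^3\Delta)$ nonzero points of a lattice or its dual. It contains none unless $r^3\Delta\gg1$.

Group the $h\in\Lambda^*\setminus0$ into classes $\max(1,|h_i|)\asymp2^{t_i}$, and put $|t|=t_1+t_2+t_3$.

- If $2^{|t|}\asymp n2^{-j}$ with $j\ge0$, take $H_i\asymp2^{t_i+j/3}$. The class has $O(2^{-j}\Delta_H)$ points, and it is empty unless $2^j\ll\Delta_H$. This proves $\rho\gg n/\log n$. Each pair $(H,j)$ serves $O(1)$ classes, so these classes contribute $O(n^{-\theta}\sum_{\mathcal H}\Delta_H^\theta)$ to $R_\theta$.
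- If $2^{|t|}\asymp n2^j$ with $j\ge0$, take any $H$ with $H_i\ll2^{t_i}$. The class has $O(2^j\Delta_H)$ points, and each $(H,j)$ serves $O\{(j+1)^2\}$ classes. These contribute $O(n^{-\theta}\sum_{\mathcal H}\Delta_H)$.

With (15), this proves the bounds for $R_\theta$ and $c_{\rm WD}$.

Finally, $(n-1)c_{\rm WP}^3$ is the sum of $\prod_i|y_i|^{-2}$ over the nonzero $y\in\Lambda\cap[-\frac12,\frac12)^3$. Group these into classes $|y_i|\asymp2^{-t_i}$, where $1\le2^{t_i}\le n$.

- If $2^{|t|}\asymp n2^{-j}$ with $j\ge0$, take any $H$ with $H_i\gg2^{t_i}$ and argue as in the second case above. The contribution is $O(n^2\sum_{\mathcal H}\Delta_H)$.
- If $2^{|t|}\asymp n2^j$ with $j\ge0$ and all $t_i\ge j/3$, take $H_i\asymp2^{t_i-j/3}$ and argue as in the first case. The contribution is $O(n^2\sum_{\mathcal H}\Delta_H^2)$.
- Otherwise suppose $t_3<j/3$. Put $r^2=2^{t_3-j}$ and take $H\asymp(r2^{t_1},r2^{t_2},1)$. The projection of $\operatorname{diag}(H)\Lambda$ onto the first two coordinates has determinant $\asymp1$, and its dual embeds in the dual of $\operatorname{diag}(H)\Lambda$. A planar lattice is similar to its dual, so the projection has minimum $\gg\Delta_H^{-1/3}$. The class thus has $O(r^2\Delta_H^{2/3})$ points, and it is empty unless $r\gg\Delta_H^{-1/3}$. Each point has weight $\asymp n^2r^{-4}4^{t_3}$, and $2^{t_3}<1/r$. Summing over $t_3$ and then over $r$ gives $O(n^2\Delta_H^2)$ for each $H$.

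By (15), $c_{\rm WP}^3\ll n(\log n)^3$. ∎

## References

Badziahin, D. (2013). On multiplicatively badly approximable numbers. *Mathematika*, 59.

Badziahin, D. and Velani, S. (2011). Multiplicatively badly approximable numbers and generalised Cantor sets. *Advances in Mathematics*, 228.

Bakhvalov, N. S. (1959). On the approximate calculation of multiple integrals. *Vestnik Moskovskogo Universiteta*, 4.

Bourgain, J. and Gamburd, A. (2008). Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$. *Annals of Mathematics*, 167.

Bourgain, J. and Kontorovich, A. (2014). On Zaremba's conjecture. *Annals of Mathematics*, 180.

Bykovskii, V. A. (2012). The discrepancy of the Korobov lattice points. *Izvestiya: Mathematics*, 76.

Conlon, D., Fox, J. and Zhao, Y. (2015). A relative Szemerédi theorem. *Geometric and Functional Analysis*, 25.

Hales, T. C. (2005). A proof of the Kepler conjecture. *Annals of Mathematics*, 162.

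He, X., Gong, J. and Li, Z. (2025). Optimized and regularly repeated lattice-based Latin hypercube designs for large-scale computer experiments. arXiv:2506.04582.

Hlawka, E. (1962). Zur angenäherten Berechnung mehrfacher Integrale. *Monatshefte für Mathematik*, 66.

Kleinbock, D. Y. and Margulis, G. A. (1996). Bounded orbits of nonquasiunipotent flows on homogeneous spaces. *American Mathematical Society Translations, Series 2*, 171.

Knapp, A. W. (1986). *Representation Theory of Semisimple Groups*. Princeton University Press.

Korobov, N. M. (1959). The approximate computation of multiple integrals. *Doklady Akademii Nauk SSSR*, 124.

Kosz, D., Mirek, M., Peluse, S., Wan, R. and Wright, J. (2024). The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

Moshchevitin, N., Murphy, B. and Shkredov, I. D. (2022). On Korobov bound concerning Zaremba's conjecture. arXiv:2212.14646.

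Niederreiter, H. (1978). Quasi-Monte Carlo methods and pseudo-random numbers. *Bulletin of the American Mathematical Society*, 84.

Niederreiter, H. (1992). *Random Number Generation and Quasi-Monte Carlo Methods*. SIAM.

Oh, H. (2002). Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. *Duke Mathematical Journal*, 113.

Peres, Y. and Schlag, W. (2010). Two Erdős problems on lacunary sequences: chromatic number and Diophantine approximation. *Bulletin of the London Mathematical Society*, 42.

Rogers, C. A. (1955). Mean values over the space of lattices. *Acta Mathematica*, 94.

Shkredov, I. D. (2026). On some results of Korobov and Larcher and Zaremba's conjecture. arXiv:2603.14116.

Siegel, C. L. (1945). A mean value theorem in geometry of numbers. *Annals of Mathematics*, 46.

Weil, A. (1948). On some exponential sums. *Proceedings of the National Academy of Sciences*, 34.

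Zhang, X. (2026). Expansion in $SL_2(\mathbb Z/q\mathbb Z)$ and Zaremba's conjecture. arXiv:2605.02518.
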